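# The facial coloring conjectures hold for all large ℓ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Horňák, Lužar and Štorgel proved that every plane graph has an ℓ-facial edge-coloring with 3ℓ+1 colors when ℓ = 3, and asked for a constant beyond which this holds for every ℓ. We prove it for all ℓ ≥ 10⁶⁰. In the same range we prove the stronger Facial Coloring Conjecture for vertices. We also prove the Cyclic Coloring Conjecture for maximum face size at least 2·10⁶⁰. All three bounds are sharp.

## 1. Introduction

Plane graphs are finite and may have loops and parallel edges.

- An *ℓ-facial edge-coloring* gives different colors to any two distinct edges on a facial walk with at most ℓ+1 edges.
- An *ℓ-facial vertex coloring* gives different colors to any two distinct vertices joined by a facial walk with at most ℓ edges.
- A *cyclic coloring* gives different colors to any two distinct vertices on a common face.

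We write $\Delta^*$ for the largest number of vertices on a face.

**Previous results.** Lužar, Mockovčiaková, Soták, Škrekovski and Šugerek [12] conjectured that $3\ell+1$ colors suffice for an ℓ-facial edge-coloring. The case $\ell=1$ follows from the Four Color Theorem, and they proved the case $\ell=2$. Horňák, Lužar and Štorgel [8] proved the case $\ell=3$. Their Problem 1 asks for a constant $C$ such that the conjecture holds for all $\ell\ge C$.

Král', Madaras and Škrekovski [10] had conjectured the same bound for vertices. This was known only for $\ell=1$. To my knowledge, the best bound for large ℓ in both problems was $\lfloor 7\ell/2\rfloor+6$, due to Havet, Král', Sereni and Škrekovski [6]. Thus neither conjecture was known even asymptotically.

Borodin's Cyclic Coloring Conjecture [3] states that $\lfloor 3\Delta^*/2\rfloor$ colors suffice for a cyclic coloring. It was known for $\Delta^*=3$, for $\Delta^*=4$ [3], and for $\Delta^*=6$ [7]. Sanders and Zhao [15] proved the bound $\lceil5\Delta^*/3\rceil$. Amini, Esperet and van den Heuvel [1] proved the bound $(3/2+o(1))\Delta^*$.

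**New result.**

**Theorem 1.** *Let $G$ be a plane graph.*

1. *For every $\ell\ge10^{60}$, $G$ has an ℓ-facial edge-coloring with $3\ell+1$ colors.*
2. *For every $\ell\ge10^{60}$, $G$ has an ℓ-facial vertex coloring with $3\ell+1$ colors.*
3. *If $\Delta^*\ge2\cdot10^{60}$, then $G$ has a cyclic coloring with $\lfloor3\Delta^*/2\rfloor$ colors.*

Part 1 solves Problem 1 of [8]. The threshold is not optimized, and the edge conjecture remains open for $4\le\ell<10^{60}$.

The standard examples show that the bounds are sharp. For part 1, take three internally disjoint paths of lengths $\ell,\ell,\ell+1$ with the same ends. For part 2, and for part 3 with $\Delta^*=2\ell+1$, subdivide $\ell-1$ times each of the three edges at one vertex of $K_4$. For $\Delta^*=2\ell$, take a triangular prism and replace its three matching edges by paths on ℓ vertices.

**Method.** We show that a minimal counterexample has no three faces resembling these examples. Without such faces, $(3-10^{-7})\ell$ colors suffice (Theorem 3). Lu and Wang [11] use a similar division of cases in their proof of Wegner's conjecture for large maximum degree.

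Both [1] and [11] rely on Kahn's list edge-coloring theorem for multigraphs. In facial coloring a long face is not a clique, and we use a different approach. We construct a fractional coloring by a weighted version of Reed's argument [13, §21.3], with demands in the sense of [9]. We then round it using Baker's layering technique [2] and the Local Lemma. Gluing by color permutations and extending by Hall's theorem are familiar in this subject [6, 8].

## 2. Systems and standard tools

A *system* is a finite bipartite multigraph embedded in the sphere. Its two vertex classes are called *points* and *hubs*, and its edges are also called *incidences*. The incidences at a hub have a cyclic order. The *distance* between two of them is their distance in that order, and an *interval* is a set of consecutive incidences.

Two distinct points *conflict* if they have incidences at a common hub at distance at most ℓ. A *coloring* of a system gives different colors to conflicting points. A system is *simple* if it has no parallel edges. A *dense triple* consists of three hubs, each of degree at most $2.01\ell$, any two of which have at least $0.99\ell$ common neighbors.

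From now on, $\ell\ge10^{60}$.

**Theorem 2.** *Every system has a coloring with $3\ell+1$ colors. If all hubs have degree at most $2\ell$, then $3\ell$ colors suffice.*

**Theorem 3.** *Every simple system without a dense triple has a coloring with at most $(3-10^{-7})\ell$ colors.*

*Proof of Theorem 1 from Theorem 2.* For parts 1 and 2 we may assume that $G$ is connected. Take the midpoints of the edges, or the vertices, as points. Put a hub in each face and join it to each occurrence of a point along the boundary walk.

For part 3, join the hub of each face once to each vertex of that face, and put $\ell=\lfloor\Delta^*/2\rfloor$. Any two neighbors of a hub then conflict. Use the first assertion of Theorem 2 if $\Delta^*$ is odd, and the second if it is even. ∎

Besides Hall's theorem, we use the following known results.

**(T1)** [5] If every subgraph $H$ of a graph satisfies $|E(H)|\le t|V(H)|$, where $t$ is an integer, then the graph has an orientation with out-degrees at most $t$. One can take $t=3$ for simple planar graphs, and $t=2$ if they are also bipartite.

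**(T2)** [14] A planar graph of radius at most $h$ has treewidth at most $3h+1$.

**(T3)** [4]; see also [16]. Let $t,\Delta\ge3$. A graph of treewidth at most $t$ and maximum degree at most $\Delta$ has a *tree-partition* with bags of size at most $24t\Delta$. This is a partition of the vertices into bags, indexed by the nodes of a tree, such that the ends of each edge lie in equal or adjacent bags.

**(T4)** Chernoff's bound. If $X$ is a sum of independent indicator variables and $0<\varepsilon<1$, then $\Pr(X<(1-\varepsilon)\mathbb EX)\le\exp(-\varepsilon^2\mathbb EX/2)$.

**(T5)** The Local Lemma; see [13]. Consider finitely many events, each of probability at most $p$ and each determined by some members of a family of independent variables. Suppose each event shares variables with at most $D$ events, itself included. If $epD\le1$, then with positive probability none occurs.

## 3. Theorem 3 implies Theorem 2

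Fix one of the two assertions of Theorem 2, and let $k\in\{3\ell+1,3\ell\}$ be its number of colors. Let $M$ be a counterexample with the fewest edges. All the operations below preserve the property that hubs have degree at most $2\ell$.

**Step 1: $M$ is simple.** Suppose that two edges $e,e'$ join a point $x$ to a hub $f$. They form a closed curve. For $i=1,2$, let $M_i$ consist of $x$, $f$, $e$, and everything on the $i$th side of the curve. By minimality, we can color both systems with colors $1,\dots,k$ so that $x$ gets color $k$.

Two points of $M_i$ that conflict in $M$ also conflict in $M_i$. Every other conflict comes from two incidences at $f$ on opposite sides of $e$ or of $e'$, at distances $s,t\ge1$ from it with $s+t\le\ell$. There are at most $\ell(\ell-1)$ such pairs. They involve at most $2\ell-2$ points on each side. These points conflict with $x$, so none has color $k$.

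Call an ordered pair of colors *forbidden* if it occurs on such a pair of points. It suffices to permute the colors $1,\dots,k-1$ in $M_2$ so that no forbidden pair is identified. If this is impossible, Hall's theorem gives nonempty color sets of sizes $a,b$, with $a+b\ge k$, between which all pairs are forbidden. Since $a,b\le2\ell-2$, we have $a,b\ge\ell+2$. This contradicts $ab\le\ell(\ell-1)$, so $M$ is simple.

By Theorem 3, $M$ has a dense triple $f_1,f_2,f_3$. Let $S_i$ be the set of common neighbors of the two hubs other than $f_i$. Let $T_i$ be the set of points of degree two in $S_i$.

**Step 2: $|T_i|\ge0.86\ell$.** By symmetry take $i=3$. The paths $f_1xf_2$ with $x\in S_3$ divide the sphere into open regions, each bounded by a cycle $f_1xf_2y$.

We claim that a region containing no edge at $f_1$ or $f_2$ contains no edge at all. Otherwise, use minimality to color the cycle with its inside, and separately the cycle with its outside. The points $x,y$ conflict in both systems. After a permutation, the two colorings agree on $x,y$ and together color $M$, a contradiction.

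Let $D_0$ be the region containing $f_3$. Since $M$ contains no $K_{3,3}$, at most two points are adjacent to all three hubs. The points of $S_2\setminus S_3$ lie in $D_0$, so at least $0.99\ell-2$ edges at $f_1$ lie in $D_0$. Hence at most
$$2.01\ell-0.99\ell-(0.99\ell-2)=0.03\ell+2$$
edges at $f_1$ lie in other regions. The same holds at $f_2$.

Thus at most $0.06\ell+5$ regions contain an edge. Each point of $S_3\setminus T_3$ is on the boundary of such a region. Therefore $|T_3|\ge0.99\ell-0.12\ell-10\ge0.86\ell$.

**Step 3: $|S_i|\le\ell$.** Again take $i=3$. The edges at $f_1$ that are not in $D_0$ form an interval of size at most $1.03\ell$, which contains all edges to $S_3$. All but at most $0.06\ell$ members of this interval are within distance ℓ of every member. The same holds at $f_2$. By Step 2, some $x\in T_3$ is therefore within distance ℓ of all of $S_3$ at both hubs.

This point conflicts with at most $4\ell-(|S_3|-1)$ points. If all hubs have degree at most $2\ell$, it conflicts with at most $4\ell-2-(|S_3|-1)$ points. Deleting $x$ destroys no conflict between other points, so by minimality $x$ conflicts with at least $k$ points. In either case $|S_3|\le\ell$.

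**Step 4: the contradiction.** Put $T=T_1\cup T_2\cup T_3$, and let $Z$ be the set of points outside $T$ that are adjacent to some $f_i$. At most $3(2.01-1.72)\ell<\ell$ edges join $Z$ to the three hubs.

Delete all of $T$ except one point of $T_2$ and one point of $T_3$. Contract the four edges at these two points. This merges $f_1,f_2,f_3$ into one hub of degree less than ℓ. By minimality the resulting system has a coloring with $k$ colors. The points of $Z$ get distinct colors, so all conflicts of $M$ outside $T$ are respected.

Give each $x\in T$ the list of colors not used on points of $Z$ that share a hub with $x$. It suffices to choose distinct representatives of these lists. We check Hall's condition for a nonempty set $U\subseteq T$.

If $U$ meets at most two of the sets $T_i$, then $|U|\le2\ell\le k-|Z|$, and every list has at least $k-|Z|$ colors.

Suppose $U$ meets all three. A color missing from all its lists is used on exactly one point of $Z$, and that point is adjacent to at least two of the hubs. It therefore lies in $(S_1\cup S_2\cup S_3)\setminus T$. By Step 3, at most $3\ell-|T|$ colors are missing. The union of the lists thus has at least $|T|\ge|U|$ colors.

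So $M$ has a coloring with $k$ colors, a contradiction. ∎

## 4. Set-up for Theorem 3

For the rest of the paper, $M$ is a simple system without a dense triple. Put
$$\theta=10^{-6},\qquad q=10^8,\qquad n=10^9,\qquad \eta=10^{-21},$$
$$m=\lfloor\ell/q\rfloor,\qquad L=\ell+2m,\qquad R=L+1\le(1+3\cdot10^{-8})\ell .$$

**Main incidences.** Orient $M$ with out-degrees at most two, using (T1). An incidence is *main* if it is directed from its point to its hub, and *extra* otherwise. Each point has at most two main incidences, and each hub has at most two extra incidences. Two distinct main incidences are *near* if they are at the same hub at distance at most ℓ.

Define a graph $E$ on the points. Join two points if they share a hub at which at least one of them has an extra incidence. The pairs for which both incidences are extra form a planar graph. Direct each other pair from the point with the main incidence to the point with the extra one; this gives out-degrees at most four. So every subgraph of $E$ has at most seven times as many edges as vertices.

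We can therefore fix an order of the points in which **each point has at most 14 earlier $E$-neighbors**. Every conflict is an edge of $E$ or comes from two near main incidences.

**Segments and blocks.** Cut the cyclic order at each hub into intervals of $m$ incidences, the last possibly shorter. Call these *segments*. Group them into *blocks* of $q$ consecutive segments, again with the last possibly shorter. A block has at most ℓ incidences. Allowing for two partially covered pieces and one short piece, we obtain:

- an interval of size at most $2\ell+1$ meets at most 5 blocks;
- an interval of size at most $3\ell$ meets at most 6 blocks;
- an interval of size at most $\ell+1$ meets at most $q+3$ segments.

Let $W$ be the set of points with two main incidences. These are at distinct hubs, the *main hubs* of the point. Partition $W$ into *bundles* according to the pair of blocks containing the main incidences. Partition it more finely into *strands* according to the pair of segments. A bundle is *light* if it has fewer than $\theta R$ points. A strand is a *cell* if it has at least $\eta\ell$ points.

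Splitting each hub into its blocks shows that the bundles are the edges of a simple planar graph on the blocks. Similarly, the strands are the edges of a simple planar graph on the segments. Orient each of these two graphs with out-degrees at most three. Each bundle now has a *tail block*, and each strand has a *tail segment*.

**An auxiliary graph.** Let $Y$ be the graph on $W$ in which two points are adjacent if they have main incidences at a common hub at distance at most $L$.

For $x\in W$, let $\mu(x)$ count the points of $W$, including $x$, that have the same main hubs as $x$ and are within distance $L$ of $x$ at both. The closed neighborhood of $x$ satisfies
$$|N_Y[x]|\le4R-\mu(x).\tag{1}$$
Also, $\mu(x)$ is at least the size of the bundle of $x$. Define
$$\lambda(x)=\frac1{2R+\max\{\mu(x),\theta R\}},\qquad \Lambda=\frac2{2+\theta}>0.998 .$$
The weight of a set always means the sum of the weights of its elements.

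## 5. The weight of a clique

A set of incidences at a hub is *close* if any two of them are at distance at most $L$. We use the same word for the corresponding set of points.

**Lemma 4.** *Let $A,B$ be nonempty sets of incidences at a hub, contained in disjoint intervals. Suppose every member of $A$ is within distance $L$ of every member of $B$.*

1. *If $A$ is not close, then $B$ is close, $|A|+2|B|\le2R$, and $A$ can be partitioned into two close sets. Moreover, at most $H(H+1)$ ordered pairs in $A$ have distance greater than $L$, where $H=R-|B|$.*
2. *In all cases, $|A|+|B|\le2R$.*
3. *If $A$ and $B$ are close and $|A|+|B|>R$, then the hub has degree at most $2L+1$.*

*Proof.* Let the hub have degree $d$, and number its incidences modulo $d$.

(1) Let $\{0,\dots,j-1\}$ be the minimal interval that contains $B$ and avoids $A$. Thus $0,j-1\in B$. Let $y,y'\in A$ have distance greater than $L$, where $j\le y<y'\le d-1$. In particular, $d\ge2R$.

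The arc from $y$ through $y'$ to $0$ has length greater than $L$, so $y\le L$. Similarly, $d-y'+j-1\le L$. It follows that $B\subseteq[0,L]$, so $B$ is close.

Put $s=y-j+1$ and $t=d-y'$. Then $1\le s,t\le R-j$. Since $y,y'$ have distance greater than $L$, also $s+t>R-j$. There are $(R-j)(R-j+1)/2$ such pairs $(s,t)$, and $R-j\le H$. This proves the bound on ordered pairs.

We have $A\subseteq[-L,-1]\cup[1,L]$, which gives the two close sets. Finally, $A$, $B$ and the translate $B-R$ lie in the interval $[-R,L]$ of size $2R$. They are pairwise disjoint, because $z-R$ has distance $R>L$ from $z$ for each $z\in B$. Hence $|A|+2|B|\le2R$.

(2) By (1), one of the sets is close. All of $A\cup B$ is within distance $L$ of any member of that set.

(3) The set $A\cup B$ is close, and we may assume it contains $0$. If $d\ge2R$, it contains at most one of $i$ and $i-R$ for each $1\le i\le L$. Its size is then at most $R$. ∎

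**Lemma 5.** *Every clique $K$ of $Y$ satisfies $\lambda(K)\le\Lambda$.*

*Proof.* This is immediate if $|K|\le2R$, so assume $|K|>2R$. The pairs of main hubs of the points of $K$ intersect pairwise. So either they all contain one hub, or they are the three pairs from a set of three hubs.

We use two consequences of the Jordan curve theorem. First, the common neighbors of two hubs occur in opposite cyclic orders at those hubs. Second, for distinct hubs $u,v,w$, two points with main hubs $u,v$ cannot alternate around $u$ with two points with main hubs $u,w$.

Suppose all points of $K$ have the main hub $u$. For this paragraph, keep only the main incidences of $K$; this does not increase distances. Partition $K$ according to the other main hub. The partition is noncrossing around $u$, so some class $z_1,\dots,z_t$ is an interval. Let $v$ be its other main hub, and put $i=\lceil t/2\rceil$. The distance between $z_i$ and $z_j$ is $|i-j|$ at $v$, and at most $|i-j|$ at $u$. Thus every point of $K$ is within distance $L$ of $z_i$ at $u$. This gives $|K|\le2L+1$, a contradiction.

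So $K$ consists of three nonempty classes $A,B,C$, one for each pair from three hubs. Lemma 4 applies to any two classes at their common hub. Write their sizes as $aR,bR,cR$, and put $s=a+b+c>2$. Any two of $a,b,c$ have sum at most 2.

Say that $A$ *wraps* $B$ if $A$ is not close at their common hub, and similarly for the other pairs. In that case $a+2b\le2$, and $B$ does not wrap $A$.

No class wraps both others, since adding the two inequalities would give $s\le2$. If all three classes wrapped another, they would do so cyclically, and adding the three inequalities would again give $s\le2$. So there are at most two wrapping classes.

Let $\varphi(t)=t/(2+t)$, which is increasing and concave. A subset of a class that has size $tR$ and is close at both its hubs has weight at most $\varphi(t)$. A nonwrapping class is such a set, and a wrapping class splits into two such sets. Hence $K$ splits into five such sets, some possibly empty. If $s\le12/5$, then
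$$\lambda(K)\le5\varphi(s/5)\le30/31<\Lambda .$$
Assume now that $s>12/5$.

*No class wraps.* If $s>2.99$, then $a,b,c>0.99$. By Lemma 4(3), the three hubs then form a dense triple, which is excluded. So
$$\lambda(K)\le3\varphi(2.99/3)=897/899<0.998 .$$

*Exactly one class wraps.* Say $A$ wraps $B$. From $a+2b\le2$ and $a+c\le2$ we get $a+b\le(4-c)/2$. By concavity and the Cauchy–Schwarz inequality,
$$\lambda(K)\le3\varphi\Big(\frac{4-c}6\Big)+\varphi(c)=4-\frac{36}{16-c}-\frac2{2+c}\le4-\frac{(6+\sqrt2)^2}{18}<0.95 .$$

*Two classes wrap.* Call them $B$ and $C$. They do not wrap each other mutually, so we may assume that $B$ wraps $A$. If $C$ wraps $B$, then
$$5s=(b+2a)+2(c+2b)+3(a+c)\le12,$$
a contradiction. So both wrap $A$. Now $s\le a+2$ and $s\le4-3a$, which give $2/5<a<8/15$.

For $y\in B$, let $n_y$ count the points of $B$ at distance greater than $L$ from $y$ at the hub shared with $A$. Lemma 4(1) gives
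$$\sum_{y\in B}n_y\le0.6R\,(0.6R+1)\le0.362R^2 .$$
Since $B$ is close at its other hub,
$$\lambda(y)\le\frac1{2R+|B|-n_y}\le\frac{1+n_y/(2R)}{2R+|B|}.$$
Thus $\lambda(B)\le\psi(b)$, where $\psi(t)=(t+0.181)/(2+t)$. Likewise $\lambda(C)\le\psi(c)$. The function $\psi$ is increasing and concave, and $b+c\le2$. Therefore
$$\lambda(K)\le\varphi(8/15)+2\psi(1)=\frac4{19}+\frac{2.362}3<0.998 .\qquad∎$$

## 6. A fractional coloring

Give $x\in W$ the *demand* $d(x)=1-\theta/2$ if its bundle is light, and $d(x)=1$ otherwise. Put $\tau=(3-\theta/2)R$.

**Lemma 6.** *There is a random independent set $I$ of $Y$ with $\Pr(x\in I)=d(x)/\tau$ for every $x\in W$.*

*Proof.* We first check that
$$|N_Y[x]|+\frac{\Lambda\, d(x)}{\lambda(x)}\le2\tau .\tag{2}$$
If $\mu(x)\ge\theta R$, then by (1) the left side is at most $6R-(1-\Lambda)(2R+\mu(x))\le6R-\theta R$. Otherwise the bundle of $x$ is light, and the left side is at most $4R+2R(1-\theta/2)=6R-\theta R$.

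For nonempty $U\subseteq W$, choose an independent set $J$ of maximum size in $Y[U]$, with probability proportional to $\prod_{y\in J}\lambda(y)$. Put $p_U(y)=\Pr(y\in J)$, which is zero for $y\notin U$.

Fix $x\in U$, and let $O$ be the event that $x$ has exactly one neighbor in $J$. For a maximum independent set $J'$ containing $x$, let $Q(J')$ be the set of neighbors $y\in U$ of $x$ such that $J'-x+y$ is independent. Then $Q(J')\cup\{x\}$ is a clique, since otherwise $x$ could be replaced by two vertices. Each outcome in $O$ is uniquely of the form $J'-x+y$ with $y\in Q(J')$. By Lemma 5,
$$\Pr(O)=\sum_{J'\ni x}\Pr(J=J')\frac{\lambda(Q(J'))}{\lambda(x)}\le p_U(x)\Big(\frac\Lambda{\lambda(x)}-1\Big).$$
If $x\notin J$, then $x$ has a neighbor in $J$. So $2\le2\cdot\mathbf 1_{x\in J}+|N_Y(x)\cap J|+\mathbf 1_O$ always holds. Taking expectations,
$$2\le\sum_{y\in N_Y[x]}p_U(y)+\frac{\Lambda\,p_U(x)}{\lambda(x)} .\tag{3}$$

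Now run the following process from time 0. At each time, let $U$ be the set of vertices that have accumulated less than their demand, and let each $y$ accumulate at rate $p_U(y)$. While $U$ is nonempty, the rates sum to at least one. So $U$ becomes empty at a finite time $t_0$, after finitely many changes.

Integrate (3) for a vertex $x$ that stays in $U$ until $t_0$. Together with (2), this gives $t_0\le\tau$. Finally, choose a uniformly random time in $[0,\tau]$ and sample $I$ from the distribution in use at that time. After $t_0$, take $I=\emptyset$. ∎

## 7. Assigning colors to cells

**Lemma 7.** *Let $P$ be a planar graph of maximum degree at most $\Delta$, where $\Delta\ge3$. Let $r$ be a positive integer, and put $h=2rn$. There is a family of $n^2$ partitions of $V(P)$, with parts of size at most $(96h\Delta^2)^h$, such that each ball of radius $r$ lies in a single part for all but at most $2n$ of the partitions.*

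*Proof.* We may assume that $P$ is connected. Given an integer-valued function $\rho$ and $i\in\{0,\dots,n-1\}$, call the level sets of $\lfloor(\rho-2ri)/h\rfloor$ the *$i$-bands* of $\rho$. A set on which $\rho$ takes values in $[a-r,a+r]$ is split between $i$-bands for at most one $i$. This is because $(a-r,a+r]$ contains only one multiple of $2r$.

First let $\rho$ be the distance from a fixed vertex. Each band induces a graph of treewidth at most $3h+1\le4h$. To see this, delete all later levels, contract all earlier levels to one vertex, and apply (T2).

By (T3), each band has a tree-partition with bags of size at most $w=96h\Delta$. Root its tree, and let $\rho'$ assign to each vertex the depth of its bag. The parts of the partition indexed by $(i,i')$ are the components of the $i'$-bands of $\rho'$ within the $i$-bands of $\rho$.

Both functions change by at most one along an edge of their domain. So a ball of radius $r$ is split at the first stage for at most one $i$. For every other $i$, it is split at the second stage for at most one $i'$. Since the ball is connected, it lies in one part in all remaining cases.

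The bags meeting a part form a subtree with at most $h$ levels, in which each bag has at most $w\Delta$ children. The part therefore has at most $w\sum_{j<h}(w\Delta)^j\le(w\Delta)^h$ vertices. ∎

Let $k_0$ be the least multiple of $n^2$ that is at least $\tau$. Then
$$2.9\ell\le k_0\le(3-4\cdot10^{-7})\ell .\tag{4}$$

Two distinct cells *clash* if a point of one and a point of the other have near main incidences. Every cell is a clique of $Y$. Since $L=\ell+2m$, the union of two clashing cells is also a clique.

**Lemma 8.** *We can assign a set $\Phi(C)\subseteq\{1,\dots,k_0\}$ to each cell $C$ so that $|\Phi(C)|\ge(1-3/n)\,d(C)$ and clashing cells get disjoint sets.*

*Proof.* Define a graph $P$ on the segments. Join segments that are consecutive at a hub, and join the two segments of each cell. This graph is planar, as we see by replacing each hub by a small circle through its segments. Its degrees are at most $2+m/(\eta\ell)\le\Delta:=10^{14}$.

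Choose one of the two segments of each cell as its *anchor*. Anchors of clashing cells are at distance at most $q+4\le r:=2q$ in $P$. Apply Lemma 7. Here $h=4\cdot10^{17}$, so the parts have size at most $S:=\exp(5\cdot10^{19})$. Assign each of the $n^2$ partitions to $k_0/n^2$ of the colors.

For each color $c$ and each part $Q$ of its partition, take an independent copy $I_{c,Q}$ of the random set from Lemma 6. Put $c$ in $\Phi(C)$ if the ball of radius $r$ about the anchor of $C$ lies in one part $Q$, and $I_{c,Q}$ meets $C$.

If two clashing cells both received $c$, they would use the same part $Q$. Then $I_{c,Q}$ would contain two vertices of a clique. So clashing cells get disjoint sets.

Each $I_{c,Q}$ meets the clique $C$ with probability $d(C)/\tau\ge d(C)/k_0$. Hence $|\Phi(C)|$ is a sum of independent indicators with mean at least $(1-2/n)\,d(C)\ge\eta\ell/2$. By (T4) with $\varepsilon=1/n$,
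$$\Pr\big(|\Phi(C)|<(1-3/n)\,d(C)\big)\le\exp\Big(-\frac{\eta\ell}{4n^2}\Big)\le\exp(-2.5\cdot10^{20}).$$

The events for two cells share a variable only if their anchors lie in a common part of some partition. Each segment anchors at most $\Delta$ cells. So each event shares variables with at most $n^2S\Delta<\exp(10^{20})$ events, and (T5) completes the proof. ∎

## 8. Proof of Theorem 3

### Loose and rigid points

The following points are *loose*. For some of them we designate one main incidence as a *guest*.

- Every point outside $W$ is loose and has no guest.
- Every point of a strand that is not a cell is loose. Its guest is its incidence in the tail segment of the strand.
- In each cell $C$ contained in a light bundle, we choose $\lceil\theta|C|/2\rceil\le\theta|C|$ points to be loose. The guest of each is its incidence in the tail block of the bundle.

All other points are *rigid*. Main incidences that are not guests are *homes*. A rigid point has two homes. A loose point has at most one home and at most one guest.

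Each segment is the tail of at most three strands, and each block is the tail of at most three bundles. So the number of guests in a block is at most
$$3q\eta\ell+3\theta^2R\le g:=4\cdot10^{-12}\ell .$$

Let $C^\circ$ be the set of rigid points of a cell $C$. Then $|C^\circ|\le d(C)$. After discarding colors from the sets in Lemma 8, we may assume that
$$(1-3/n)|C^\circ|\le|\Phi(C)|\le|C^\circ| .\tag{5}$$
Call a bundle *small* if it has fewer than $\ell/20$ points.

### The first pass

Process the points in the order fixed in Section 4.

Give a rigid point of a cell $C$ a color from $\Phi(C)$ that is not yet used on $C^\circ$ or on an earlier $E$-neighbor. If there is none, leave the point uncolored. This can happen only when at most 14 colors of $\Phi(C)$ remain unused on $C^\circ$. By (5), at most $3|C|/n+14$ points of $C^\circ$ are left uncolored.

Give a loose point $x$ a color from $\{1,\dots,k_0\}$ that avoids the following.

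- **(a)** The colors of its earlier $E$-neighbors.
- **(b)** If $x$ has a home $e$: the colors of earlier loose points with a home near $e$, and all sets $\Phi(C)$ such that a point of $C^\circ$ has a home near $e$.
- **(c)** If $x$ has a guest $e'$: the colors of earlier points with a guest near $e'$.
- **(d)** If $x$ has a guest $e'$: all sets $\Phi(C)$ such that $C$ lies in a small bundle whose tail block has an incidence within distance ℓ of $e'$.

In (b), the loose points and all points of the sets $C^\circ$ involved have distinct incidences within distance $\ell+m$ of $e$. By (5), this rule excludes at most $2\ell+2m$ colors. Rules (a), (c) and (d) exclude at most $14$, $5g$ and $5\cdot3\cdot\ell/20$ colors, respectively. The total is less than $2.8\ell<k_0$. So every loose point is colored.

No edge of $E$ is monochromatic. Colored points with near homes have different colors, by the rule for rigid points, Lemma 8 and (b). Points with near guests have different colors by (c). So every remaining violation involves a home near a guest of the same color. Call such a home *struck*.

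Uncolor every point that has a struck home. The resulting partial coloring respects all conflicts.

### Few points are uncolored

The homes among the ℓ incidences on one side of a guest are pairwise near. A guest therefore strikes at most two homes. The guests that can strike a home in a given block lie in at most six blocks. Hence each block contains at most $12g$ struck homes.

Fix a block $\beta$. We count the points that have a main incidence in $\beta$ and a struck home anywhere. For at most $12g$ of them the incidence in $\beta$ is struck, and for at most $g$ it is a guest.

Any other such point has two homes, so it is rigid. Its bundle joins $\beta$ to a block $\beta'$ that contains its struck home. By (d), this bundle cannot be small with tail $\beta'$. So either its tail is $\beta$, which holds for at most three bundles, or it is not small, which holds for at most twenty bundles at $\beta$. Each of these bundles contributes at most $12g$ points. The total count is at most $12g+g+23\cdot12g=289g$.

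The cells with a segment in $\beta$ have total size at most ℓ, so there are at most $1/\eta$ of them. Including the rigid points left uncolored in the first pass, the number of uncolored points with a main incidence in $\beta$ is at most
$$289g+\frac{3\ell}n+\frac{14}\eta\le5\cdot10^{-9}\ell .$$

### The second pass

Color the uncolored points greedily, in the same order, using only new colors. A point has at most two main incidences, and the incidences near them lie in at most ten blocks. So it has at most $5\cdot10^{-8}\ell$ conflicts with uncolored points through near main incidences. It also has at most 14 earlier $E$-neighbors. Thus at most $10^{-7}\ell$ new colors are needed.

By (4), the total number of colors is at most $(3-3\cdot10^{-7})\ell$. This proves Theorem 3, and with it Theorems 2 and 1. ∎
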